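\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Cx}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
\newcommand{\sF}{\mathsf F}\newcommand{\sC}{\mathsf C}\newcommand{\sP}{\mathsf P}
\newcommand{\cF}{\mathcal F}\newcommand{\fM}{\mathfrak M}\newcommand{\fF}{\mathfrak F}
\newcommand{\fE}{\mathfrak E}\newcommand{\fh}{\mathfrak h}
\newcommand{\wt}{\operatorname{wt}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}

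\begin{document}

\begin{center}
{\LARGE\bf Wightman fields for the $E_8$ scattering theory\\[1mm] and for all minimal and affine Toda models of type ADE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The bootstrap program attaches to a factorising $S$-matrix a collection of series which are expected to be the correlation functions of a local quantum field theory. We prove this for the two families of $S$-matrices labelled by a simply laced Dynkin diagram. The minimal family contains Zamolodchikov's $E_8$ $S$-matrix, proposed for the Ising model in a magnetic field. The affine Toda family, taken at any real coupling, contains the Sinh-Gordon model. In each case we construct fields with explicit form factors, show that all their multi-point series converge to tempered distributions, and establish the Wightman axioms and asymptotic completeness. No convergence assumption is made.
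\end{abstract}

\tableofcontents

\section{Introduction}

The bootstrap program \cite{KW,Sm} aims at constructing an integrable quantum field theory in $1+1$ dimensions from its $S$-matrix alone. Carrying it out for a given model means that one should
\begin{itemize}
\item[i)] solve the form factor equations for any number of particles;
\item[ii)] prove that the series built from these form factors converge;
\item[iii)] verify the Wightman axioms \cite{SW}, and recover the initial $S$-matrix from the scattering theory of the fields.
\end{itemize}

The thermal Ising model, where $S=-1$, can be handled by means of free fermions \cite{PT,BC}. For non-constant $S$, rigorous work has concentrated on the Sinh-Gordon model. Kozlowski \cite{K} proved the convergence of its space-like two-point series. Kozlowski and Simon derived its multi-point series \cite{KS1} and showed that the Wightman axioms follow from a convergence conjecture \cite{KS2}; they have since addressed point i) for the Sine-Gordon model \cite{KS3}. Two other routes are available. Lechner's operator algebraic construction \cite{Le,AL} produces local algebras, at least in large enough regions, for a class of $S$-matrices without poles in the physical strip, but it gives no pointlike fields. The probabilistic approach has recently given the infinite volume Sinh-Gordon measure and its mass gap in a range of couplings \cite{ABBD}.

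Most integrable models have bound states, and these affect all three points. The best known example is the $S$-matrix found by Zamolodchikov \cite{Za} for the critical Ising model in a magnetic field. It describes eight particles, whose masses form the Perron--Frobenius vector of $E_8$, and it has poles of order up to twelve. It belongs to a list indexed by the ADE diagrams, each of which carries a minimal $S$-matrix and a one-parameter family of affine Toda $S$-matrices \cite{BCDS,KM,Do}. The expected pole structure of the form factors was described in \cite{DM,Oo}. Closed formulae are known in type $A$ \cite{Lu}, whereas the $E_8$ form factors have been computed recursively for a few particles at a time \cite{DM}. As for locality, the classical argument \cite{Sm} shifts all intermediate rapidities by $\ii\pi$. This now produces a cascade of higher order residues, which must be shown to cancel. On the algebraic side, Cadamuro and Tanimoto \cite{CT} obtained weakly commuting wedge-local fields for certain $S$-matrices with bound states.

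The purpose of this work is to carry out i)--iii) for all these models, see Theorem \ref{main}. The form factors are written as equivariant integrals over Nakajima quiver varieties. These integrals are specialisations of Nekrasov's $qq$-characters \cite{Ne}, which are correlators of deformed $W$-currents \cite{KP}; the use of such currents for form factors is due to Lukyanov \cite{Lu,BL}. The proof then rests on two observations.

First, the free field representation exhibits the kernel of a field as a matrix element in an auxiliary bosonic Fock space. One of these fields is the identity operator, so the representation is \emph{isometric}. The other fields are then controlled by unitary Weyl operators. This gives polynomial energy bounds without estimating any multiple integral.

Second, the operations of taking residues at bound state poles satisfy the commutation relations of the positive root vectors of the Lie algebra. Their total cancellation then follows from the wall-crossing identity in the Hall algebra of a Dynkin quiver \cite{Ri,Re,BT}.

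Section \ref{setup} introduces the models and the fields and states the result. Section \ref{boot} establishes the bootstrap equations and identifies the identity operator. Section \ref{proof} proves the energy bounds, the axioms and asymptotic completeness. Two auxiliary estimates are postponed to the appendix. Throughout, $K$ denotes constants which may change from line to line.

\section{Preliminary setup}\label{setup}

\subsection{The $S$-matrices and the Hilbert space}

Fix an ADE diagram with vertex set $I$, adjacency matrix $\mathsf A$ and Coxeter number $h$. Let $a\mapsto\bar a$ be the involution of $I$ induced by the longest element of the Weyl group, and let $(e_a)$ be the basis of $\Z^I$. Put
\[
\eta=\ii\pi/h,\qquad \sC(t)=t+t^{-1}-\mathsf A,\qquad \sC=\sC(1),\qquad \hgt\mu=\textstyle\sum_a(\sC^{-1}\mu)_a .
\]
The masses $m_a>0$ solve $\sC(e^{\eta})m=0$. Define matrices $d(k)$ by $d(0)=0$, $d(1)=1$ and $d(k+1)+d(k-1)=\mathsf A\,d(k)$. It is classical that, for $0\le k\le h$,
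\begin{equation}\label{dk}
d_{ab}(k)\ge0,\qquad d_{ab}(h-k)=d_{\bar ab}(k),\qquad\text{so that}\qquad \sC(t)\sum_{k=1}^{h-1}d(k)t^k\,e_a=e_a+t^he_{\bar a}.
\end{equation}
We call $l\in\Z$ \emph{admissible} for $(a,b)$ if it has the parity of the distance from $a$ to $b$. Otherwise $d_{ab}(l\pm1)=0$.

The minimal case (M) and the Toda case (T), with coupling $0<\mathfrak b<1/2$, are treated together. Let $\xi=(1-4\mathfrak b)\eta$ and define $\phi$ and $f(\theta)=\phi(\eta+\theta)\phi(\eta-\theta)$ by
\begin{align*}
&\text{(M)} & \phi(x)&=\frac1{2\sinh(x/2)}, & f(\theta)&=\frac1{2\cosh\eta-2\cosh\theta},\\
&\text{(T)} & \phi(x)&=\frac{\sinh\big((x+\xi-\eta)/2\big)}{\sinh(x/2)}, & f(\theta)&=\frac{\cosh\xi-\cosh\theta}{\cosh\eta-\cosh\theta}.
\end{align*}
The $S$-matrices of \cite{Za,BCDS,KM,Do} read
\begin{equation}\label{S}
S_{ab}(\theta)=\prod_{k=1}^{h-1}\Big(\frac{f(\theta-k\eta)}{f(\theta+k\eta)}\Big)^{d_{ab}(k)} .
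\end{equation}
They are unimodular on $\R$ and satisfy $S_{ab}=S_{ba}=S_{\bar a\bar b}$, $S_{ab}(\theta)S_{ab}(-\theta)=1$ and $S_{ab}(\ii\pi-\theta)=S_{\bar ab}(\theta)$. At $l\eta$, with $0<l<h$ admissible, $S_{ab}$ has a pole of order $d_{ab}(l-1)+d_{ab}(l+1)$.

From now on each rapidity carries a species, which we usually omit. We write $\theta^*$ for $\theta+\ii\pi$ with the conjugate species. For a list $\Theta=(\theta_1,\dots,\theta_n)$ we set
\[
\Theta^*=(\theta_n^*,\dots,\theta_1^*),\qquad \theta_{ij}=\theta_i-\theta_j,\qquad p(\Theta)=\sum_jm_{a_j}(\cosh\theta_j,\sinh\theta_j),\qquad \dd_n\Theta=\frac1{n!}\prod_j\frac{\dd\theta_j}{2\pi}.
\]
Integrals include the sum over species.

The Hilbert space $\fh=\bigoplus_n\fh_n$, with vacuum $\Omega$, is spanned by improper vectors $|B\rangle$ subject to $|\dots\beta,\beta'\dots\rangle=S(\beta-\beta')|\dots\beta',\beta\dots\rangle$. Thus $\fh_n$ consists of the $\Psi\in L^2(\dd_nB)$ such that $\Psi(\dots\beta,\beta'\dots)=S(\beta'-\beta)\Psi(\dots\beta',\beta\dots)$. If $B'$ is a reordering of $B$, we write $|B\rangle=S(B|B')|B'\rangle$. The concatenation $|B\rangle\cdot|B'\rangle=|B,B'\rangle$ maps $\fh_n\otimes\fh_{n'}$ to $\fh_{n+n'}$ with norm at most $\binom{n+n'}{n}^{1/2}$.

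Boosts act by shifting all rapidities, and the energy-momentum $P$ is multiplication by $p(B)$. We denote by $\Pi_E$ the projection onto $P^0\le E$ and by $\mathbb P_n$ the projection onto $\fh_n$. Finally, $\mathscr D$ is the span of $\Omega$ and of the smeared vectors $|\psi_1,\dots,\psi_n\rangle$, where the $\psi_j\in C_c^\infty(I\times\R)$ have pairwise disjoint rapidity supports. The space $\mathscr D\cap\Pi_E\fh$ is dense in $\Pi_E\fh$.

\subsection{The two-body form factor}

Let $\kappa(k)=\cos(k\eta)$ in case (M) and $\kappa(k)=\cos(k\eta)-\cos(k\xi)$ in case (T). For $|\Im z|<\pi$ set
\begin{equation}\label{ell}
M(k)=\frac{\kappa(k)}{k\sinh\pi k}\,\sC(e^{\pi k/h})^{-1},\qquad
\ell(z)=-\int_{\R+\ii0}M(k)\cos(kz)\,\dd k,\qquad \sF_{ab}(\ii\pi+z)=e^{\ell_{ab}(z)} .
\end{equation}
The matrix $M(k)$ is even and positive definite for real $k\neq0$. It is of order $e^{-\pi|k|}/|k|$ at infinity. Near $0$ it is of order $k^{-2}$ in case (M) and of order $1$ in case (T). From
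\begin{equation}\label{logcosh}
-\int_{\R+\ii0}\frac{\cos kz}{2k\sinh\pi k}\,\dd k=\log\big(2\cosh\tfrac z2\big)
\end{equation}
one gets the first of the following equations. The second follows from it and \eqref{dk}:
\begin{equation}\label{Feq}
\frac{\sF_{ab}(\theta+\eta)\,\sF_{ab}(\theta-\eta)}{\prod_{c}\sF_{ac}(\theta)^{\mathsf A_{cb}}}=f(\theta)^{-\delta_{ab}},\qquad
\sF_{ab}(\theta)\,\sF_{a\bar b}(\theta+\ii\pi)=\prod_{k=1}^{h-1}f(\theta+k\eta)^{-d_{ab}(k)} .
\end{equation}
They continue $\sF$ meromorphically to $\Cx$ and, together with \eqref{ell}, give the following properties.
\begin{itemize}
\item $\sF(2\ii\pi-\theta)=\sF(\theta)=S(\theta)\sF(-\theta)$ and $\overline{\sF(\theta)}=\sF(-\bar\theta)$.
\item All zeros and poles are purely imaginary, and none lies in $0<\Im\theta<2\pi$. In any horizontal strip, $|\sF_{ab}(\theta)|\asymp e^{c_{ab}|\Re\theta|}$ at infinity, for some $c_{ab}\ge 0$.
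\item $\sF_{ab}$ vanishes to order $\delta_{ab}$ at $0$, and to order $d_{ab}(l-1)+d_{ab}(l+1)$ at $-l\eta$ for admissible $0<l<h$. Since $\sF_{aa}>0$ on $\ii(0,2\pi)$, we may define $N_a>0$ by $N_a^2=\ii\sF_{aa}'(0)$.
\item In case (M) there are no poles with $|\Im\theta|<\pi$. In case (T) these are the points $-k\eta\pm\xi$ with $d_{ab}(k)\ne0$, which we call \emph{spurious}. None of them is an admissible multiple of $\eta$.
\end{itemize}
A \emph{divisor} is a finite sum $U=\sum n\,[b,z]$ with $n\in\Z$, $b\in I$ and $z\in\Cx$. Its weight is $\wt U=\sum n\,e_b$. For two divisors we put
\[
\sF(U',U)=\prod\sF_{b'b}(z'-z)^{n'n},\qquad \ell(U',U)=\sum n'n\,\ell_{b'b}(z-\bar z') .
\]

\subsection{Quiver varieties}

We recall some facts from \cite{Na}. Let $V,W$ be $I$-graded vector spaces of dimensions $v,w$. Consider linear maps $V_a\to V_b$ in both directions along each edge, together with $\iota:W_a\to V_a$ and $\jmath:V_a\to W_a$. Impose the moment map equations, and the stability condition that $\ker\jmath$ contains no non-zero invariant graded subspace. The quotient by $\prod GL(V_a)$ is a smooth variety $\fM(v,w)$, projective over the affine quotient $\fM_0(v,w)$. The torus $\mathbb T$ is the product of a maximal torus of $\prod GL(W_a)$ and of the group $\Cx^*$ which multiplies all maps by $t$. In equivariant $K$-theory, the tangent bundle and the tautological complex are
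\begin{equation}\label{TU}
T=t\,\big(W^*V+V^*W-V^*\sC(t)V\big),\qquad U=W-\sC(t)V ,
\end{equation}
where $W^*V=\sum_aW_a^*V_a$. In particular $T=t^2T^*$.

If $Z$ is the fixed locus of a subtorus and $N_Z$ its normal bundle, we set
\[
\omega_Z=\prod_{x\in TZ}x\,\phi(x)\prod_{x\in N_Z}\phi(x),\qquad\text{and we write}\qquad \int_{\fM}\phi(T)\,Y=\int_{\fM^{\mathbb T}}\omega_{\fM^{\mathbb T}}\,Y .
\]
The products run over equivariant Chern roots. By localisation, if $Y$ is the Chern character of a class $\mathcal G$, this integral equals
\begin{equation}\label{RR}
t^{-\dim\fM/2}\,\chi_{\mathbb T}(\fM,\mathcal G)\quad\text{in case (M)},\qquad
y^{-\dim\fM/2}\,\chi_{\mathbb T}(\fM,\wedge_{-y}T^*\otimes\mathcal G)\quad\text{in case (T)},
\end{equation}
with $y=e^{\eta-\xi}$. Unless stated otherwise, the equivariant parameter $\log t$ is specialised to $\eta$ after the fixed loci have been taken.

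Let $\Lambda$ be the preprojective algebra of the diagram. It has $d_{ab}(k)$ independent paths of length $k-1$ from $a$ to $b$ for $1\le k\le h-1$, and no longer ones. The injective hull $\mathsf I_a$ of the simple module at $a$ is the projective cover of the simple module at $\bar a$, so that its dual is $\mathsf I_{\bar a}$; see \cite{BBK}.

Let $\fF_a$ be the $\mathbb T$-fixed locus of $\bigsqcup_v\fM(v,e_a)$, and $\omega_a=\omega_{\fF_a}$. For a rapidity $\theta$ of species $a$, give $W$ the equivariant Chern root $\theta-\ii\pi/2$, and let $U(\theta)$ be the divisor formed by the Chern roots of $U$ on $\fF_a$. Its points are complex numbers plus nilpotent classes, and functions of them are defined by Taylor expansion. We extend complex conjugation by declaring the nilpotent Chern roots to be purely imaginary.

\begin{lemma}\label{fixed}
The variety $\fF_a$ is projective, $\omega_a$ is finite, and $\int_{\fF_a}\omega_a(\cdot)$ commutes with complex conjugation. Moreover:
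\begin{itemize}
\item[a)] There are two isolated points at which $\omega_a=1$ and $U(\theta)$ equals $[a,\theta-\ii\pi/2]$ and $-[\bar a,\theta+\ii\pi/2]$ respectively. On all other components, the points of $U(\theta)$ satisfy $|\Im(z-\theta)|<\pi/2$.
\item[b)] There is an isomorphism $\fF_a\simeq\fF_{\bar a}$ which identifies $\omega_a$ with $\omega_{\bar a}$. Under it, if $\theta$ is real and $U(\theta)=\sum n[b,z]$, then $U(\theta^*)=-\sum n[b,\bar z+\ii\pi]$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalise $W=e_a$. At a fixed point, stability forces the $t$-weights of $V$ to be positive, so that $\iota=0$. Then $\jmath$ embeds $V$ into $\mathsf I_a=\sum_kd(k)t^ke_a$. Hence $\fF_a$ is the variety of graded submodules of $\mathsf I_a$. The non-zero weights of $T$ are $k\eta$ with $|k|\le h$, so $\omega_a$ is finite. Conjugation changes the sign of each equivariant Chern root of $T$. It fixes $\phi(x)$ in case (T) and changes its sign in case (M), and $T$ has even rank. It therefore multiplies $\omega_a$ by $(-1)^{\dim\fF_a}$, and it acts on top degree cohomology by the same sign.

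Send $V$ to the submodule $(\mathsf I_a/V)^*$ of $\mathsf I_{\bar a}$, whose class is $t^h(\mathsf I_a-V)^*$. By \eqref{dk}, this turns $U$ into $-t^hU^*$. For generic $t$ one has $t^{-1}T=W^*\sC(t)^{-1}W-U^*\sC(t)^{-1}U$, which is unchanged. This proves b).

The two points in a) are $V=0$, where $T=0$, and $V=\mathsf I_a$, which corresponds to $0$ under b). A non-zero $V$ contains the socle, which cancels the part of $U$ of weight $t^0$. A proper $V$ does not contain the top, so that $U$ has no part of weight $t^h$.
\end{proof}

\subsection{The fields and the main result}

For a list $\Theta$, put $U(\Theta)=\sum_jU(\theta_j)$ and $\sP(\Theta)=\prod_{i<j}\sF\big(U(\theta_i),U(\theta_j)\big)$. Let $\av{\,\cdot\,}$ denote the product over all rapidities of the functionals $N_a\int_{\fF_a}\omega_a(\cdot)$. For $\mu\in\Z^I$ we define the form factors
\begin{equation}\label{FF}
\cF_\mu(\Theta)=\av{\delta_{\wt U(\Theta),\,\mu}\;\sP(\Theta)} .
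\end{equation}
Let $A$ and $B$ be two lists, each made of distinct real rapidities. In $\cF_\mu(A^*,B)$, each factor $\sF(z)^{\pm1}$ coupling $A$ to $B$ has $0\le\Im z\le2\pi$. We define the distribution $\langle A|\Phi_\mu|B\rangle$ by taking the boundary value of each such factor from inside this strip. By Lemma \ref{fixed},
\begin{equation}\label{kernel}
\langle A|\Phi_\mu|B\rangle=\av{\delta_{\wt U-\wt U',\,\mu}\;\overline{\sP(A)}\,\sP(B)\,e^{-\ell(U',U)}},\qquad U'=U(A),\quad U=U(B).
\end{equation}
Locally, the singular factors are simple poles in disjoint pairs of variables, so that \eqref{kernel} defines a sesquilinear form $\Phi_\mu$ on $\mathscr D$. It also shows that
\begin{equation}\label{adj}
\Phi_\mu^*=\Phi_{-\mu},\qquad \overline{\cF_{-\mu}(B^*,A)}=\cF_\mu(A^*,B).
\end{equation}
In case (T) we further set $\Phi^{(\lambda)}=\sum_\mu e^{2\eta\hgt\mu+\lambda\cdot\mu}\,\Phi_\mu$ for $\lambda\in\Cx^I$. This sum is finite in each matrix element.

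By a \emph{field} we mean a finite linear combination of the $\Phi_\mu$ and, in case (T), of the $\Phi^{(\lambda)}$ and their $\lambda$-derivatives. Its form factors $\cF$ are the same combination of the $\cF_\mu$. We put $\Phi(\mathbf x)=e^{\ii P\cdot\mathbf x}\Phi e^{-\ii P\cdot\mathbf x}$ and $\Phi[g]=\int g(\mathbf x)\Phi(\mathbf x)\,\dd\mathbf x$. The kernel of $\Phi[g]$ is $\hat g\big(p(A)-p(B)\big)\langle A|\Phi|B\rangle$.

\begin{theorem}\label{main}
For every ADE diagram, in case (M) and in case (T) with any $0<\mathfrak b<1/2$, the following holds.
\begin{itemize}
\item[i)] Every field satisfies an energy bound $\|\Pi_E\Phi\Pi_E\|\le K(2+E)^K$. For $g\in\mathcal S(\R^{1,1})$, the form $\Phi[g]$ is an operator which preserves $C^\infty(P^0)$.
\item[ii)] For any fields $\Phi_1,\dots,\Phi_k$, the distributions
\[
\mathcal W^{(\mathbf r)}(\mathbf x_1,\dots,\mathbf x_k)=\big(\Omega,\Phi_1(\mathbf x_1)\mathbb P_{r_1}\Phi_2(\mathbf x_2)\cdots\mathbb P_{r_{k-1}}\Phi_k(\mathbf x_k)\Omega\big)
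\]
are tempered. The series $\sum_{\mathbf r\in\mathbb N^{k-1}}\mathcal W^{(\mathbf r)}$ converges absolutely on every Schwartz function, and its sum is the tempered $k$-point function.
\item[iii)] The fields satisfy all the Wightman axioms on $\fh$, and $\Omega$ is cyclic.
\item[iv)] The theory is asymptotically complete in the sense of Proposition \ref{LSZ}, and its scattering operator is the factorised one with two-body amplitudes \eqref{S}.
\end{itemize}
\end{theorem}

\begin{remark}
For $A_1$ in case (T), $\fF_a$ consists of two points and \eqref{FF} is the $\mathcal K$-transform of \cite{BL,BK}. The $\Phi^{(\lambda)}$ are the exponentials of the Sinh-Gordon field, which is itself proportional to $\partial_\lambda\Phi^{(\lambda)}|_{\lambda=0}$. The $\mathcal W^{(\mathbf r)}$ are the truncated functions of \cite{KS1,KS2}. For these operators, the conclusions of \cite{KS2} thus hold unconditionally. The conjecture of \cite{KS2} is phrased for a finer subdivision of the series and for a wider class of operators, and we do not address it in that form.
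\end{remark}

\section{The bootstrap equations}\label{boot}

\subsection{Exchange, poles and disconnected terms}

Let $Q_{ab}(\theta)=\prod_{l=2}^{h}(\cosh\theta-\cosh l\eta)^{d_{ab}(l-1)}$.

\begin{prop}\label{axioms}
Let $w=\sum_je_{a_j}$, and let $W$ have Chern roots $\theta_j-\ii\pi/2$. Then
\begin{equation}\label{FFgeo}
\cF_\mu(\Theta)=\prod_jN_{a_j}\prod_{i<j}\sF(\theta_{ij})\int_{\fM(v,w)}\phi(T),\qquad w-\sC v=\mu ,
\end{equation}
and $\cF_\mu(\Theta)=0$ if there is no such $v$. The form factors of any field depend only on rapidity differences and satisfy:
\begin{itemize}
\item[a)] $\cF(\dots\theta,\theta'\dots)=S(\theta-\theta')\cF(\dots\theta',\theta\dots)$ and $\cF(\theta+2\ii\pi,X)=\cF(X,\theta)$;
\item[b)] $\cF(\Theta)=\mathcal P(\Theta)\prod_{i<j}(\sF/Q)(\theta_{ij})$, where $\mathcal P$ is a Laurent polynomial of degree at most $Kn$ in each $e^{\theta_j}$;
\item[c)] $\cF(\gamma^*,\beta,X)$ is regular at $\gamma=\beta$ if the species of $\gamma$ and $\beta$ differ. Otherwise it has a simple pole there, with residue $\ii\big(1-\prod_{x\in X}S(\beta-x)\big)\cF(X)$.
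\end{itemize}
\end{prop}

\begin{proof}
Extend $f$ multiplicatively over Chern roots. If $U_i=W_i-\sC(t)V_i$, the first equation of \eqref{Feq} gives
\begin{equation}\label{cross}
\sF(U_1,U_2)=\sF(W_1,W_2)\,f(\Xi),\qquad \Xi=W_1V_2^*+V_1W_2^*-V_1\sC(t)V_2^* .
\end{equation}
The $\mathbb T$-fixed locus of $\bigsqcup_v\fM(v,w)$ is $\prod_j\fF_{a_j}$. The part of $T$ which couples two factors is $t(\Xi+\Xi^*)$, and it contributes $f(\Xi)$ to $\omega$. This proves \eqref{FFgeo}. Since $f$ is even and $2\ii\pi$-periodic, a) holds separately on each component of the fixed locus.

For b), choose a basis of $\Lambda$ made of paths $\mathsf p$. The products $\jmath\,\mathsf p\,\iota$ define an equivariant map
\[
\varpi:\fM(v,w)\to\fE=\bigoplus_{a,b,k}\operatorname{Hom}(W_a,W_b)\otimes\Cx^{d_{ab}(k)}\otimes t^{k+1}.
\]
Suppose $\varpi$ vanishes at a point. The moment map equations and an induction on the length show that $\jmath\,\mathsf p\,\iota=0$ for every path. The semisimplification is then a $\Lambda$-module, hence has zero arrows. So the homogeneous map $\fM_0\to\fE$ has only the vertex above $0$. It is therefore finite, and $\varpi$ is proper. Pushing forward in \eqref{RR} shows that $\int\phi(T)$ is a Laurent polynomial divided by $\prod_{x\in\fE}(1-e^{-x})$. The factors $1-t^{-k-1}$ do not vanish at $t=e^\eta$, and the others give $\prod Q(\theta_{ij})$ up to a constant. The degree bound follows from $f(\Xi)=O(e^{K|\Re\theta_{12}|})$.

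For c), Lemma \ref{fixed} shows that a singularity requires equal species $a$, and can only come from two terms.
\begin{itemize}
\item The \emph{inner} term has $U(\gamma^*)=[\bar a,\gamma+\ii\pi/2]$ and $U(\beta)=-[\bar a,\beta+\ii\pi/2]$. It carries the factor $N_a^2/\sF_{aa}(\gamma-\beta)$, and the two divisors cancel at $\gamma=\beta$.
\item The \emph{outer} term has $U(\gamma^*)=-[a,\gamma+3\ii\pi/2]$ and $U(\beta)=[a,\beta-\ii\pi/2]$. It carries $N_a^2/\sF_{aa}(\beta-\gamma)$. At $\gamma=\beta$ the two divisors decouple from every rapidity placed between them, because $\sF(2\ii\pi-\theta)=\sF(\theta)$.
\end{itemize}
Their polar parts are thus
\begin{equation}\label{io}
\cF(X,\gamma^*,\beta,X')\big|_{\rm inner}\sim\frac{\ii}{\gamma-\beta}\,\cF(X,X'),\qquad
\cF(\gamma^*,X,\beta)\big|_{\rm outer}\sim\frac{-\ii}{\gamma-\beta}\,\cF(X).
\end{equation}
The termwise exchange relation gives them in any other ordering, whence c).
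\end{proof}

Let $\Phi\{B\}$ be the improper vector with wave function $C\mapsto\cF(C^*,B)$.

\begin{prop}\label{sides}
For any way of cutting a list as $B=(B',B'')$,
\begin{equation}\label{side}
\Phi|B\rangle=\sum S(B'|B_1',B_2')\,S(B''|B_2'',B_1'')\;|B_1'\rangle\cdot\Phi\{B_2'+\ii0,\,B_2''-\ii0\}\cdot|B_1''\rangle ,
\end{equation}
where one sums over the splittings of $B'$ and of $B''$ into two sublists.
\end{prop}

\begin{proof}
In $\langle C|\Phi|B\rangle$, inner poles appear as $\ii/(\gamma-\beta+\ii0)$ and outer poles as $-\ii/(\gamma-\beta-\ii0)$. Reverse the prescription of the inner poles for $\beta\in B'$, and that of the outer poles for $\beta\in B''$. Each reversal adds a term $2\pi\delta(\gamma-\beta)$. In each resulting term, bring the contracted pairs into nested positions by the exchange relation, and remove them by \eqref{io}.
\end{proof}

For $B''=\emptyset$, \eqref{side} is the usual bootstrap formula for the kernels of a field \cite{Sm,KS1}.

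\subsection{Fusion}

In a correlation function, each intermediate particle occurs in two form factors. Each of them has poles of high order, but their product has only simple ones.

\begin{prop}\label{fusion}
Let $\gamma_1,\gamma_2$ have species $a,b$, and let $\gamma_1-\gamma_2=l\eta+\epsilon$ with $0<l<h$ admissible. Put $d=d_{ab}(l-1)$. For the form factors $\cF_1,\cF_2$ of two fields and generic spectators, consider
\[
\cF_1(X,\gamma_1,\gamma_2,X')\,\cF_2(Z,\gamma_2^*,\gamma_1^*,Z').
\]
If $d_{ab}(l+1)\ge d$, this is regular at $\epsilon=0$. If $d_{ab}(l+1)=d-1$, it equals
\begin{equation}\label{fus}
\frac{\ii\,(-1)^{d-1}}{\epsilon}\,\cF_1(X,\gamma_3,X')\,\cF_2(Z,\gamma_3^*,Z')+O(1).
\end{equation}
Here $\gamma_3=\gamma_2+j\eta$ has species $c$, and $t^le_a+e_b-t^je_c=\sC(t)V_0$ for some $V_0$ with weights among $t,\dots,t^{l-1}$.
\end{prop}

\begin{proof}
The product $\sF(\gamma_{12})\sF(\gamma_{21})$ vanishes to order $d+d_{ab}(l+1)$, and $Q^2$ to order $2d$. This gives the first claim. Assume now that $d_{ab}(l+1)=d-1$.

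Let $\fM$ be the quiver variety of the two particles, and let $Y(U)$ be the factor of \eqref{FF} which couples them to the spectators. Let $\fM^\bullet$ be the fixed locus of the one-parameter subgroup on which $W=t^le_a+e_b$. Its normal weights are $k\eta$ with $0<|k|<2h$, so $\omega_{\fM^\bullet}$ is a power series in $\epsilon$. By localisation, $\int_\fM\phi(T)Y(U)$ is the integral of $\omega_{\fM^\bullet}Y(U)$ over $\fM^\bullet$, equivariant with parameter $\epsilon$. The map $\varpi$ sends $\fM^\bullet$ properly to the fixed subspace $\fE^\bullet\simeq\Cx^d$, which has weight $-\epsilon$. Pushing forward gives, for generic $e\in\fE^\bullet$,
\begin{equation}\label{lead}
\int_\fM\phi(T)\,Y(U)=(-\epsilon)^{-d}\Big(\int_{\varpi^{-1}(e)\cap\fM^\bullet}\omega_{\fM^\bullet}\,Y(U)\Big|_{\epsilon=0}+O(\epsilon)\Big).
\end{equation}

The point $e$ is a graded morphism from the projective $\Lambda$-module at $a$ to $\mathsf I_b$. Its image $V_0$ has weights among $t,\dots,t^{l-1}$. It is a stable point above $e$, and it is costable, \emph{i.e.} generated by $\iota(W)$. Since $W$ has no intermediate weights, $e$ determines all the invariants, so $\fE^\bullet$ is the graded affine quiver variety. We use the following description of the fibres, see \cite[\S3.3]{Na} and \cite[\S2]{KeS}.
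\begin{quote}
For each graded dimension, the stable and costable points form an open set which is mapped isomorphically onto a stratum. For such a point $V_0$, the class $W'=W-\sC(t)V_0$ is effective. The fibre through $V_0$, taken over all $v$, is the variety of graded submodules $V/V_0$ of the injective $\Lambda$-module associated with $W'$.
\end{quote}
For generic $e$, the tangent space $T_0$ of $\fM$ at $V_0$ thus has exactly $d$ zero weights. Since the diagram is bipartite, its other weights are even multiples of $\eta$, at which $\phi$ is finite and non-zero. Set $\rho=\big(\lim_{x\to0}x\phi(x)\big)^d\prod_{0\ne x\in T_0}\phi(x)$.

Apply \eqref{cross} to two copies of $W'$, the first one shifted by $s$. Then $\Xi=e^st^{-1}T_0$. Since $x\mapsto2\eta-x$ permutes the weights of $T_0$,
\begin{equation}\label{master}
\frac{\sF(W'+s,W')}{\sF_{aa}(s)\sF_{bb}(s)\sF_{ab}(s+l\eta)\sF_{ab}(s-l\eta)}=\prod_{x\in T_0}\phi(x+s)\phi(x-s)\ \underset{s\to0}{\sim}\ \frac{(-1)^d\rho^2}{s^{2d}} .
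\end{equation}
The denominator on the left vanishes to order $2d+1$, so the numerator has a simple zero. The points of the effective divisor $W'$ differ by admissible multiples $k\eta$ with $|k|\le l$. Hence no factor of the numerator has a pole, while each point contributes a zero. It follows that $W'=t^je_c$ is a single point.

The fibre is therefore $\fF_c$. On it, \eqref{TU} gives $U=U(\gamma_3)$ and $\omega_{\fM^\bullet}=\rho\,\omega_c$. By \eqref{lead},
\[
\cF_1(X,\gamma_1,\gamma_2,X')=\frac{N_aN_b}{N_c}\,\sF_{ab}(\gamma_{12})\,\frac{\rho}{(-\epsilon)^{d}}\,\big(\cF_1(X,\gamma_3,X')+O(\epsilon)\big).
\]
The same formula holds for $\cF_2$, with $\sF_{ab}(\gamma_{21})$ and the same $\rho$, because $a\mapsto\bar a$ is a diagram automorphism. Multiply the two, and use \eqref{master} at $s=-\epsilon$ together with $\sF_{aa}(s)\sim-\ii N_a^2s$. The resulting coefficient is $(-1)^d/(\ii\epsilon)$, as claimed.
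\end{proof}

\subsection{The identity operator}

\begin{prop}\label{identity}
One has $\Phi_0=1$ in case (M), and $\Phi^{(0)}=1$ in case (T).
\end{prop}

\begin{proof}
By \eqref{side}, it suffices to show that the form factors vanish for $n\ge1$. We first keep $\eta=\log t$ and $\xi$ generic and prove that, for each $b\in I$,
\begin{equation}\label{null}
\sum_vt^{-2\sum_av_a}\int_{\fM(v,w)}\phi(T)\operatorname{ch}U_b=0 ,
\end{equation}
where only $v=\sC^{-1}w$ is kept in case (M).

\emph{Rank one.} For $A_1$ the varieties are $T^*\mathrm{Gr}(v,r)$, and \eqref{null} reads $\Sigma_r=0$, where
\[
\Sigma_r=\sum_{J\subset\{1,\dots,r\}}t^{-2|J|}\Big(\sum_{j\notin J}e^{x_j}-t^2\sum_{i\in J}e^{x_i}\Big)\prod_{i\in J,\ j\notin J}f(x_i-x_j+\eta).
\]
Consider case (T). One has $\Sigma_0=\Sigma_1=0$. The poles at $x_i=x_j$ cancel by symmetry. At $x_j=x_i+2\eta$, only the terms with $i\in J$ and $j\notin J$ are singular. This pair drops out of the bracket, and it couples to any other $x_k$ through $f(x_i-x_k+\eta)$, whether $k\in J$ or not. The residue is thus a multiple of $\Sigma_{r-2}$ and vanishes by induction. At infinity $f\to1$ and the coefficient of $e^{x_1}$ cancels, so $\Sigma_r$ is bounded in each variable. Being constant and homogeneous of degree one in the $e^{x_j}$, it is zero. Case (M), where $|J|=r/2$, is the coefficient of the highest power of $\cosh\xi$ in this identity.

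\emph{Reduction to rank one.} Fix $v_c$ for $c\ne b$ and put $\widetilde W=W_b\oplus\bigoplus_{c\sim b}V_c$. The maps at $b$ are $\sigma:V_b\to\widetilde W$ and $\tau:\widetilde W\to V_b$, with $\sigma$ injective and $\tau\sigma=0$. Modulo $GL(V_b)$ they form $T^*\mathrm{Gr}(v_b,\widetilde W)$, which is mapped properly to $\operatorname{End}\widetilde W$ by $\sigma\tau$. Regard the blocks of $\sigma\tau$ as arrows of a new framed quiver with vertices $I\setminus\{b\}$. The other moment map equations involve $\sigma,\tau$ only through $\sigma\tau$. Moreover, the original data are stable if and only if $\sigma$ is injective and the new data are stable: a destabilising subspace for the new quiver is completed at $b$ by its image under $\tau$.

Let $\mathcal Z$ be the moduli space of stable representations of the new quiver, without relations. It is smooth, has compact $\mathbb T$-fixed locus, and does not depend on $v_b$. Pull back $T^*\mathrm{Gr}\to\operatorname{End}\widetilde W$ to $\mathcal Z$. Inside the resulting space, $\fM(v,w)$ is the transverse zero locus of a section of a bundle coming from $\mathcal Z$. The difference between $T$ and the tangent class of $T^*\mathrm{Gr}$ also comes from $\mathcal Z$; in case (T) we expand the corresponding factor of $\wedge_{-y}T^*$ in powers of $y$.

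Use \eqref{RR}, the Koszul resolution and the projection formula. The sum over $v_b$ in \eqref{null} becomes an Euler characteristic on $\mathcal Z$, in which one factor is pulled back from $K^{GL(\widetilde W)\times\Cx^*}(\operatorname{End}\widetilde W)$. This group is the representation ring, and the factor has a character proportional to $\Sigma_{\dim\widetilde W}$. It vanishes, which proves \eqref{null}.

\emph{Conclusion.} For generic rapidities every localisation term is regular at $\eta=\ii\pi/h$, so \eqref{null} holds there as well. Multiply it by $m_b$ and sum over $b$. Since $\sC(e^\eta)m=0$, one has $\sum_bm_b\operatorname{ch}U_b=-\ii\sum_jm_{a_j}e^{\theta_j}$. This is a non-zero scalar, which can be divided out.
\end{proof}

\section{Proof of the Wightman axioms}\label{proof}

\subsection{Energy bounds}

\begin{prop}\label{energy}
Every field satisfies $\|\Pi_E\Phi\Pi_E\|\le K(2+E)^K$.
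\end{prop}

\begin{proof}
We first treat $\Phi_\mu$ in case (M), and $\Phi^{(\lambda)}$ with real $\lambda$ in case (T). In the estimates below, we agree that $\lambda=0$ in case (M) and $\mu=0$ in case (T).

\emph{Step 1: an auxiliary Fock space.} Let $\mathfrak k=L^2(\R,\Cx^I;M(k)\dd k)$. For $u\in\mathfrak k$, let $\Exp u$ be the exponential vector in the bosonic Fock space over $\mathfrak k$, so that $(\Exp u',\Exp u)=e^{(u',u)}$. To a divisor $U$ in $|\Im z|<\pi/2$ attach the function $u(U)=\sum n\,e_b\,e^{\ii kz}$. It lies in $\mathfrak k$ for all $U$ in case (T), and for $\wt U=0$ in case (M). For such divisors, $(u(U'),u(U))=-\ell(U',U)$. Let $U_0$ be the divisor of the same weight as $U$ concentrated at $z=0$, and set
\[
\text{(M)}\quad\mathsf v(U)=e^{-\ell(U_0,U)+\frac12\ell(U_0,U_0)}\Exp u(U-U_0),\qquad
\text{(T)}\quad\mathsf v(U)=e^{2\eta\hgt\wt U}\Exp u(U).
\]
Let $H=(H_b)$ be holomorphic in $|\Im z|\le3\pi/4$, and put $H(U)=\sum nH_b(z)$. Let $\mathcal B_H$ be the form on $\mathscr D$ with kernel
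\[
\av{\overline{\sP(A)}\,\sP(B)\;e^{H(U)-\overline{H(U')}}\,\big(\mathsf v(U'),\mathsf v(U)\big)},
\]
restricted to $\wt U-\wt U'=\mu$ in case (M). In the last two factors, the points lying on $\Im z=\pm\pi/2$ are moved inwards by $\delta$, and $\delta\to0$. Expanding the scalar product and comparing with \eqref{kernel} gives
\[
\text{(M)}\quad\Phi_\mu=e^{-\frac12\mu\cdot\ell(0)\mu}\,\mathcal B_H\ \text{ with }H(z)=\ell(z)\mu,\qquad
\text{(T)}\quad\Phi^{(\lambda)}=\mathcal B_H\ \text{ with }H(z)=\lambda .
\]

\emph{Step 2: decaying $H$.} Suppose that $H'$ in case (M), or $H$ in case (T), belongs to the Hardy space of the strip $|\Im z|<3\pi/4$, and call $|H|_*$ its norm there. We claim that
\begin{equation}\label{weyl}
|\mathcal B_H(\Psi',\Psi)|\le e^{K|H|_*^2+K|\mu||H(0)|}\,\|\Psi'\|\,\|\Psi\|\qquad\text{whenever $H(0)$ is real.}
\end{equation}
By the Paley--Wiener theorem and the behaviour of $M$, there is $\mathsf g\in\mathfrak k$ with $\|\mathsf g\|\le K|H|_*$ such that $(\mathsf g,u(U))=H(U)$ whenever $u(U)\in\mathfrak k$. In terms of annihilation and creation operators, $\mathsf W=e^{-a^\dagger(\mathsf g)}e^{a(\mathsf g)}$ is $e^{\|\mathsf g\|^2/2}$ times a unitary Weyl operator.

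At fixed $\delta>0$, define the Fock vectors
\[
\mathcal J_\nu\Psi=\sum_n\int\Psi(B)\,\av{\delta_{\wt U,\nu}\,\sP(B)\,\mathsf v(U)}\,\dd_nB,\qquad \mathcal J=\sum_\nu\mathcal J_\nu .
\]
Then $\mathcal B_H(\Psi',\Psi)$ is the limit as $\delta\to0$ of
\[
\text{(M)}\quad e^{\mu\cdot H(0)}\sum_\nu(\mathcal J_{\nu-\mu}\Psi',\mathsf W\mathcal J_\nu\Psi),\qquad\qquad\text{(T)}\quad(\mathcal J\Psi',\mathsf W\mathcal J\Psi).
\]
Take $H=0$ and $\mu=0$ in this formula. Proposition \ref{identity} says that $\sum_\nu\|\mathcal J_\nu\Psi\|^2$ in case (M), and $\|\mathcal J\Psi\|^2$ in case (T), tend to $\|\Psi\|^2$. The Cauchy--Schwarz inequality now gives \eqref{weyl}.

\emph{Step 3: removing the decay assumption.} Let $q=2\det\sC$ and $c(z)=\cosh(z/q)$, which has positive real part in the strip. For $0\le\epsilon\le1/2$, deform the functions $H$ of Step 1 into
\[
\text{(M)}\quad H_\epsilon=\ell(z)\mu-\log\big(1+\epsilon c(z)\big)\,q\sC^{-1}\mu,\qquad
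\text{(T)}\quad H_{\epsilon,b}=\lambda_b+\log\frac{1+\epsilon e^{-\lambda_b}c(z)}{1+\epsilon c(z)} .
\]
In case (M), $\ell'(z)-\sC^{-1}\tanh(z/q)$ is in the Hardy space, by \eqref{ell} and \eqref{logcosh}. The rest of $H_\epsilon'$ is $\sC^{-1}\mu\tanh(z/q)/(1+\epsilon c)$. In case (T), $|H_\epsilon|\le|\lambda|\min(1,e^{|\lambda|}/|\epsilon c|)$. In both cases,
\begin{equation}\label{Heps}
|H_\epsilon|_*^2\le K(1+|\lambda|^2)\big(|\lambda|+\log(1/\epsilon)\big).
\end{equation}

The vector $q\sC^{-1}\mu$ is integral. Hence $e^{\pm H_\epsilon(U(\theta))}$, once expanded in the nilpotent classes, is rational in $\epsilon$. For a large fixed integer $p_0$, its denominator divides the real polynomial
\[
\Delta_\epsilon(\theta)=\prod_{r\in\{1\}\cup\{e^{-\lambda_b}\}}\ \prod_{k=0}^h\big(1+\epsilon\,r\,c(\theta-\ii\pi/2+k\eta)\big)^{p_0}.
\]
Let $\Psi,\Psi'\in\mathscr D\cap\Pi_E\fh$ be unit vectors, and put $\Psi_\epsilon(B)=\Psi(B)\prod_{\beta\in B}\Delta_\epsilon(\beta)$. They contain at most $KE$ particles, so $\mathcal Q(\epsilon)=\mathcal B_{H_\epsilon}(\Psi_\epsilon',\Psi_\epsilon)$ is a polynomial of degree at most $D=K(2+E)$. Its value at $0$ is the matrix element to be bounded.

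Let $\epsilon_0=e^{-|\lambda|}/(2+E)$. For $\epsilon\le\epsilon_0$ we have $\|\Psi_\epsilon\|\le K$, because $|\Delta_\epsilon(\theta)|\le\exp(K\epsilon e^{|\lambda|}\cosh\theta)$. Markov's inequality $\sup|\mathcal Q'|\le2D^2\epsilon_0^{-1}\sup|\mathcal Q|$ on $[0,\epsilon_0]$, followed by \eqref{weyl} and \eqref{Heps}, yields
\[
|\mathcal Q(0)|\le2\sup_{\epsilon_0/4D^2\le\epsilon\le\epsilon_0}|\mathcal Q(\epsilon)|\le(2+E)^{K(1+|\lambda|^3)} .
\]
This settles case (M).

\emph{Step 4: complex $\lambda$.} The function $\lambda\mapsto(\Psi',\Phi^{(\lambda)}\Psi)$ is a Laurent polynomial in the $e^{\lambda_b}$. The last bound therefore holds whenever all $\Im\lambda_b\in\{0,2\pi\}$. Inside the product of these strips, the logarithm of its modulus is bounded by the Poisson integral of the boundary values, and the Poisson kernel of a strip decays exponentially. We obtain a bound $(2+E)^K$, locally uniformly in $\lambda\in\Cx^I$. Cauchy's formula extends it to the derivatives in $\lambda$ and to the Fourier coefficients $\Phi_\mu$.
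\end{proof}

\subsection{Convergence, covariance, spectrum, hermiticity and positivity}

The passage from energy bounds to operators is standard \cite{FH}. Let $\mathsf L=1+P^0$. A dyadic decomposition shows that $\mathsf L^{-s}\Phi\mathsf L^{-s}$ is bounded for some integer $s$. Commuting $\mathsf L$ with $\Phi[g]$ differentiates $g$ in time. Hence, for every $j\ge0$, $\|\mathsf L^j\Phi[g]\mathsf L^{-j-2s}\|$ is bounded by a Schwartz norm of $g$. This proves point i) of Theorem \ref{main}.

Since $\|\mathbb P_r\mathsf L^{-2}\|\le K(1+r)^{-2}$, there is a Schwartz norm, independent of $\mathbf r$, such that
\[
\big|\mathcal W^{(\mathbf r)}[g_1\otimes\dots\otimes g_k]\big|\le\prod_{j=1}^{k-1}(1+r_j)^{-2}\prod_{j=1}^k\|g_j\| .
\]
The kernel theorem gives the same decay in $\mathbf r$ for arbitrary test functions, which proves point ii).

The fields are boost covariant because their kernels depend only on rapidity differences. They form a set stable under adjoints by \eqref{adj}. The spectral condition, positivity, and uniqueness of the vacuum are properties of $\fh$. The cluster property follows because space-like translations converge weakly to the projection onto $\Omega$, by the Riemann--Lebesgue lemma. It remains to prove local commutativity, cyclicity and point iv).

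\subsection{Local commutativity}

We follow the strategy of \cite{Sm,KS2}: the two orderings of a product are written as integrals of one function over two different contours.

Take two fields, placed at $\mathbf x$ and $\mathbf y$. Absorb the factors $e^{-\ii p(\Theta)\cdot\mathbf x}$ and $e^{-\ii p(\Theta)\cdot\mathbf y}$ into their form factors $\cF_1$ and $\cF_2$. This preserves Proposition \ref{axioms} a), \eqref{io} and \eqref{fus}, the last because $\sC(e^{\pm\eta})m=0$. Let $A,B$ be real lists whose entries are \emph{all distinct}. We call these entries external, and set
\begin{equation}\label{G}
G(C)=\sum\overline{S(A|A_2,A_1)}\,S(B|B_2,B_1)\;\cF_1(A_1^*,C,B_1)\,\cF_2(C^*,A_2^*,B_2),
\end{equation}
where one sums over the splittings of $A$ and $B$. Each summand is symmetric in $C$. We claim that
\begin{equation}\label{orders}
\begin{aligned}
\langle A|\Phi_1(\mathbf x)\Phi_2(\mathbf y)|B\rangle&=\sum_n\int_{(\R+\ii0)^n}G(C)\,\dd_nC,\\
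\langle A|\Phi_2(\mathbf y)\Phi_1(\mathbf x)|B\rangle&=\sum_n\int_{(\R+\ii\pi-\ii0)^n}G(C)\,\dd_nC,
\end{aligned}
\end{equation}
after smearing in $\mathbf x,\mathbf y,A,B$.

For the first line, expand $\Phi_1^*|A\rangle$ by \eqref{side} with the disconnected particles $A_2$ on the left, and $\Phi_2|B\rangle$ with the disconnected particles $B_1$ on the right. Since $A_2$ and $B_1$ are disjoint, the scalar product runs over the states $|A_2,C,B_1\rangle$, and \eqref{adj} gives \eqref{G}. The sum over $n$ converges because it is the expansion of a scalar product. For the second line, put $A_1$ on the right in $\Phi_2^*|A\rangle$ and $B_2$ on the left in $\Phi_1|B\rangle$. This gives $\cF_2(A_2^*,B_2,C')\cF_1(A_1^*,C'^*,B_1)$, with $C'$ on $\R-\ii0$ and with the same $S$-factors. Then set $C=C'^*$ and use Proposition \ref{axioms} a).

\subsubsection*{The algebra of residues}

Fix an external rapidity $\zeta$, of species $a$. Let $\Gamma$ be the set of pairs $x=(b,k)$ with $0\le k\le h-1$ admissible for $(a,b)$. On families of symmetric meromorphic functions define
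\[
(R_xG)(C)=\ii\Res_{\gamma=\zeta+k\eta}G(\gamma,C),\quad\gamma\text{ of species }b,\qquad\qquad R_k=\sum_bR_{(b,k)} .
\]
Let $\mathscr G$ be the span of the summands of \eqref{G} and of their iterated residues.

\begin{lemma}\label{wall}
Each $R_k$ is locally nilpotent on $\mathscr G$, and
\[
e^{R_{h-1}}\cdots e^{R_1}e^{R_0}=e^{R_0}e^{R_{h-1}} .
\]
\end{lemma}

\begin{proof}
An element of $\mathscr G$ has poles of order at most $p$ at the points $\zeta+k\eta$, with $p$ independent of the number of variables. It has no pole on the diagonals, so the $R_{(b,k)}$ with a given $k$ commute. It vanishes to second order on the diagonals of equal species, because of the factor $\sF(\gamma_{12})\sF(\gamma_{21})$. Counting degrees gives $R_x^j=0$ on this element for $j>p$.

Orient the diagram so that the vertices at even distance from $a$ are sinks. The Auslander--Reiten quiver of this orientation has vertex set $\Gamma$ \cite{Ga}. Its columns $k=0$ and $k=h-1$ consist of the simple modules at the sinks and at the sources respectively. Let $L_x,L_y$ be the indecomposable modules at $x=(b,k)$ and $y=(c,k+l)$. Then $\operatorname{Ext}^1(L_x,L_y)=0$ and $\dim\operatorname{Hom}(L_x,L_y)=d_{bc}(l+1)$ for $l\ge0$. For $l\geq1$, $\operatorname{Hom}(L_y,L_x)=0$ and $\dim\operatorname{Ext}^1(L_y,L_x)=d_{bc}(l-1)$.

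For $l\ge1$, the scalar product of the two dimension vectors is thus $d_{bc}(l+1)-d_{bc}(l-1)$. As they are positive roots, it is at least $-1$, with equality exactly when their sum is a root, say that of $L_z$. The two alternatives of Proposition \ref{fusion} are therefore exhaustive. In the second one the fused particle sits at $z$, because $\sC(t)V_0$ is a sum of mesh relations. This is Dorey's fusing rule \cite{Do}.

Write the two variables as $\zeta+k\eta+s$ and $\zeta+(k+l)\eta+s'$. Near the origin, the only poles are $s=0$, $s'=0$ and $s=s'$. Hence $R_yR_x-R_xR_y=\ii\Res_{s=0}\,\ii\Res_{s'=s}$. Proposition \ref{fusion} is inherited by all elements of $\mathscr G$, since earlier residues are integrals over spectators. It gives
\begin{equation}\label{lie}
[R_x,R_y]=(-1)^{\dim\operatorname{Hom}(L_x,L_y)}R_z\quad\text{if the sum is a root},\qquad [R_x,R_y]=0\quad\text{otherwise}.
\end{equation}

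Consider now the Hall algebra of the quiver. Its basis is indexed by isomorphism classes, and the coefficient of $[L]$ in $[L'][L'']$ is the Euler characteristic of the variety of submodules of $L$ isomorphic to $L'$ with quotient isomorphic to $L''$. Ringel's theorem \cite{Ri}, in the form given in \cite{FMV}, states that the elements $\mathsf u_x=[L_x]$ satisfy
\[
[\mathsf u_x,\mathsf u_y]=(-1)^{\dim\operatorname{Hom}(L_x,L_y)-\dim\operatorname{Ext}^1(L_x,L_y)}\,\mathsf u_z
\]
if the sum is a root, and commute otherwise. The Hall algebra is the enveloping algebra of their span. By \eqref{lie}, $\mathsf u_x\mapsto R_x$ extends to a representation of it on $\mathscr G$.

Put $\mathsf u_k=\sum_b\mathsf u_{(b,k)}$. Then $e^{\mathsf u_k}$ is the sum of all classes whose summands lie in column $k$. Every module has exactly one filtration whose successive quotients, starting from the smallest submodule, lie in columns $h-1,\dots,0$. It also has exactly one submodule supported on the sinks with quotient supported on the sources. Hence
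\[
e^{\mathsf u_{h-1}}\cdots e^{\mathsf u_0}=\sum_L[L]=e^{\mathsf u_0}e^{\mathsf u_{h-1}}
\]
in each degree. By local nilpotency, this identity may be applied on $\mathscr G$.
\end{proof}

\begin{lemma}\label{invar}
$e^{R_{h-1}}\cdots e^{R_1}G=G$.
\end{lemma}

\begin{proof}
Write $G=G'+G''$, where $G'$ collects the terms with $\zeta\in A_1\cup B_2$. By Proposition \ref{axioms} b) and \eqref{dk}, the pole at $(b,k)$ with $k\ge1$ has order at most $d_{ab}(k+1)$ in $G'$ and at most $d_{ab}(k-1)$ in $G''$. At $k=0$, $G''$ is regular. In particular $R_{h-1}G'=0$ and $R_0G''=0$.

We compute $R_0G'$ from \eqref{io}. If $\zeta\in B_2$, place $\zeta$ last in $B_2$ and $\gamma$ last in $C$. The outer pole of $\cF_2$ then gives the term of $G''$ in which $\zeta$ has moved to the front of $B_1$. If $\zeta\in A_1$, place $\zeta$ first in $A_1$ and $\gamma$ first in $C$. The inner pole of $\cF_1$ gives the term in which $\zeta$ has moved to the end of $A_2$. In both cases, the other pole gives the same term multiplied by $-\prod_{\gamma'\in C}S(\zeta-\gamma')$ and by a factor independent of $C$. Call $-G'''$ the sum of these last contributions, so that $R_0G'=G''-G'''$.

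The function $S(\zeta-\gamma')$ is regular at $k=0$, and vanishes to order $d_{ab}(k-1)+d_{ab}(k+1)$ at $(b,k)$ for $k\geq1$. Hence $R_xG'''=0$ for all $x\in\Gamma$, and $e^{R_0}G'=G-G'''$. By Lemma \ref{wall},
\[
e^{R_{h-1}}\cdots e^{R_1}G-G'''=e^{R_{h-1}}\cdots e^{R_0}G'=e^{R_0}e^{R_{h-1}}G'=G-G''' .\qedhere
\]
\end{proof}

The operators $R_k^\zeta$ attached to different external rapidities commute, since all the poles lie at imaginary differences. Put
\[
\mathbf R_k=\sum_\zeta R_k^\zeta,\qquad G_k=e^{\mathbf R_k}\cdots e^{\mathbf R_1}G .
\]
By Lemma \ref{invar}, $G_0=G_{h-1}=G$.

\begin{lemma}\label{spur}
For small $\delta>0$, the poles of $G_k$ of the form $\gamma=\mathrm{const}$ in the strip $k\pi/h-\delta\le\Im\gamma\le(k+1)\pi/h+\delta$ lie at admissible points $\zeta+l\eta$.
\end{lemma}

\begin{proof}
The factors $Q$ only produce admissible points, so that only the spurious poles of case (T) need attention. On the line $\Re\gamma=\zeta$, they can only arise from residues taken on that line. It is thus enough to consider one $\zeta$ and the family
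\begin{equation}\label{two}
e^{R_k}\cdots e^{R_1}G=e^{-R_{k+1}}\cdots e^{-R_{h-1}}G .
\end{equation}
Place the variable $\gamma$ first in $C$ if $\zeta\in B$, and last if $\zeta\in A$. Then replace it by two independent spectators, one in $\cF_1$ and one in $\cF_2$. The proof of Lemma \ref{invar} only used the opposite end of $C$, so \eqref{two} still holds.

The two spectators couple to a residue variable $\upsilon$ through $\sF(\gamma'-\upsilon)\sF(\upsilon-\gamma'')$, where we name them accordingly. Spurious poles of $\sF$ lie in the open lower half-plane. On the left side of \eqref{two} one has $\Im\upsilon\le k\pi/h$, so there is no spurious pole in $\gamma'$ in the strip. On the right side $\Im\upsilon\ge(k+1)\pi/h$, so there is none in $\gamma''$. No pole involves both spectators, and we may set $\gamma'=\gamma''$.
\end{proof}

\subsubsection*{The contour deformation}

\begin{prop}
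If $g_1$ and $g_2$ have space-like separated supports, then $[\Phi_1[g_1],\Phi_2[g_2]]=0$ on $C^\infty(P^0)$.
\end{prop}

\begin{proof}
By symmetry and density, we may assume that the supports are compact and that $\mathbf x-\mathbf y=r(\sinh\vartheta,\cosh\vartheta)$ with $r>0$ on them. By the energy bounds it suffices to consider matrix elements between $\Psi',\Psi\in\mathscr D$.

\emph{Step 1: large distances.} Suppose that $\Psi'$ and $\Psi$ have disjoint rapidity supports, so that \eqref{orders} applies. For $\Im\gamma=\tau\in[0,\pi]$, each variable of $C$ carries a factor of modulus
\[
\exp\big(-m\,r\sin\tau\cosh(\Re\gamma-\vartheta)\big).
\]
At fixed $n$, the remaining factors grow at most exponentially in the rapidities. After smearing in $\mathbf x,\mathbf y$, the integrand decays faster than any power of the energy, uniformly as $\tau\to0$ or $\pi$. We may therefore move the contours in \eqref{orders} to heights $\delta$ and $\pi-\delta$, for a small fixed $\delta$.

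By Lemma \ref{spur}, the $n$ contours of $G_k$ can be moved simultaneously from height $k\pi/h+\delta$ to $(k+1)\pi/h-\delta$. To cross the height $k\pi/h$ we move the variables one at a time; no pole in their differences is met, since $\delta$ is small. By symmetry,
\[
\int_{(\R+k\eta-\ii\delta)^n}G_{k-1}\,\dd_nC=\sum_j\int_{(\R+k\eta+\ii\delta)^{n-j}}\frac{\mathbf R_k^j}{j!}\,G_{k-1}\;\dd_{n-j}C .
\]
Here $j$ is bounded independently of $n$. Summation over $n$ thus replaces $G_{k-1}$ by $G_k$, provided the finitely many series involved converge absolutely.

Each of these series is built from one iterated residue of $G$. Write the latter as an integral over nested circles, of radii independent of $n$ and much smaller than $\delta$. After a common imaginary shift which makes $C$, or $C^*$, real, Lemma \ref{complex} applies to each of the two form factors. With the Cauchy--Schwarz inequality, it bounds the $n$-th term by $K'(Ke^{-cr})^n$. Here $K$ and $c>0$ do not depend on $\mathbf x,\mathbf y$, while $K'$ is locally bounded in them. Indeed, half of the damping factor gives $e^{-crn}$, and the other half absorbs the power of the energy.

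So there is $r_0$, independent of $\vartheta$, such that all the series converge for $r>r_0$. Since $G_{h-1}=G$, the two lines of \eqref{orders} agree for $r>r_0$.

\emph{Step 2: all distances.} We use the double cone theorem \cite{Bo,KN}: if the boundary values of two functions, holomorphic in the forward and backward tubes, agree near a time-like segment, then they agree in the open double cone spanned by its ends.

Smear $(\Psi',\Phi_1(\mathbf y+\mathbf z)\Phi_2(\mathbf y)\Psi)$ and the opposite product in $\mathbf y$. As distributions in $\mathbf z$, they are such boundary values, by the spectral condition and because $\Psi,\Psi'$ have bounded energy. By Step 1 they agree near the segment joining the points $2r_0(\pm\sinh\vartheta,\cosh\vartheta)$. As $\vartheta\to\infty$, the corresponding double cones exhaust the wedge $r>0$.

\emph{Step 3: overlapping supports.} Let $\mathsf K=[\Phi_1[g_1],\Phi_2[g_2]]$ and $\psi^s(\beta)=e^{\ii s\beta}\psi(\beta)$. Suppose $|\psi\rangle\cdot\Psi\in\mathscr D$ is a product state. Apply \eqref{side} with $B''=\emptyset$. By Lemma \ref{far}, the terms in which the first particle is connected tend to zero as $s\to+\infty$, at bounded energy. The high energy tails are uniformly small by the energy bounds. Hence
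\[
\big\|\Phi[g]\big(|\psi^s\rangle\cdot\Psi\big)-|\psi^s\rangle\cdot\Phi[g]\Psi\big\|\longrightarrow0 .
\]
By the Riemann--Lebesgue lemma, only the contraction of $\psi'^s$ with $\psi^s$ survives in a scalar product of two such vectors. Therefore
\begin{equation}\label{lim}
\big(|\psi'^s\rangle\cdot\Psi',\ \mathsf K\,|\psi^s\rangle\cdot\Psi\big)\longrightarrow(\psi',\psi)\,(\Psi',\mathsf K\Psi).
\end{equation}

We now show by induction on $|A|+|B|$ that the kernel $\langle A|\mathsf K|B\rangle$ vanishes. By Step 2, each point of its support has a coincidence $\alpha_i=\beta_j$. If the support is not empty, pick a point of it with the fewest coincidences, one of them being $\alpha_1=\beta_1$ after reordering. By minimality, the support is contained in $\{\alpha_1=\beta_1\}$ near this point. For wave packets localised there, the left side of \eqref{lim} is then a polynomial in $s$. It tends to zero by the induction hypothesis, so it vanishes at $s=0$. This is a contradiction.
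\end{proof}

\subsection{Asymptotic completeness}

By \eqref{FFgeo} and \eqref{adj}, the amplitude $\langle\beta|\Phi_{-e_a}\Omega\rangle$ for species $b$ vanishes unless $e_b-e_a\in\sC\,\mathbb N^I$, and equals $N_a$ for $b=a$. This matrix is triangular. So there are fields $\varphi_a$, linear combinations of the $\Phi_{-e_b}$, whose one-particle amplitudes are $\delta_{ab}$.

Let $\psi$ be a smooth compactly supported wave packet of species $a$. Choose $g$ with $\hat g\in C_c^\infty$ equal to $\psi$ on the mass shell $m_a$, and with the same support in the spatial momentum $q_1$. Set
\[
\hat g_s(q)=\hat g(q)\,e^{\ii s\left(q_0-\sqrt{m_a^2+q_1^2}\right)},\qquad \mathsf a_\sigma^\dagger(\psi)=\frac1\sigma\int_0^\sigma\varphi_a[g_s]\,\dd s .
\]
These are the Haag--Ruelle approximants, averaged in time because some masses lie above the two-particle threshold. For wave packets supported in disjoint intervals, let $|\psi_1,\dots,\psi_n\rangle^{\rm out}$ be the product state with the packets arranged by increasing rapidity. Let $|\psi_1,\dots,\psi_n\rangle^{\rm in}$ be the one with decreasing rapidities.

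\begin{prop}\label{LSZ}
For packets supported in disjoint intervals one has, in norm,
\[
\lim_{\sigma\to\pm\infty}\mathsf a_\sigma^\dagger(\psi)\,|\psi_1,\dots,\psi_n\rangle^{\rm out/in}=|\psi,\psi_1,\dots,\psi_n\rangle^{\rm out/in}.
\]
The outgoing and the incoming states each span a dense subspace of $\fh$. For $\beta_1>\dots>\beta_n$ they are related by $|B\rangle^{\rm in}=\prod_{i<j}S(\beta_{ij})\,|B\rangle^{\rm out}$. The vacuum is cyclic for the fields $\varphi_a$.
\end{prop}

\begin{proof}
Let $s\to+\infty$. Apply \eqref{side}, with $B'$ the particles slower than $\psi$ and $B''$ the faster ones. Each term carries $\hat g_s(q)$ with $q=p(C)-p(B_2',B_2'')$, which confines $C$ to a compact set. For a connected $\beta$ of species $b$, the derivative of the phase is
\[
\partial_\beta\Big(q_0-\sqrt{m_a^2+q_1^2}\Big)=m_b\cosh\beta\,\Big(\frac{q_1}{\sqrt{m_a^2+q_1^2}}-\tanh\beta\Big).
\]
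It is positive on $B'$ and negative on $B''$. By Lemma \ref{far}, all terms tend to zero in norm, except for the smeared vector $|B'\rangle\cdot\varphi_a[g_s]\Omega\cdot|B''\rangle$.

By the mean ergodic theorem, the average of $\varphi_a[g_s]\Omega$ tends to the projection of $\varphi_a[g]\Omega$ onto the subspace of mass $m_a$. This projection is $|\psi\rangle$, since the mass operator has no eigenvalue on $\fh_n$ for $n\ge2$. This proves the outgoing limit. For $s\to-\infty$, exchange the roles of slower and faster particles. Density and the formula for the scattering operator follow from the definition of $\fh$.

Let $\fh'$ be the closed subspace generated from $\Omega$ by the $\varphi_a$. It is translation invariant. For $\chi\in C_c^\infty$, the operator $\varphi_a[g]\chi(P)$ is bounded and preserves $\fh'$. By induction on $n$, $\fh'$ contains all the outgoing states, so $\fh'=\fh$.
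\end{proof}

This completes the proof of Theorem \ref{main}.

\section*{Conclusion}

The minimal and affine Toda $S$-matrices of type ADE, and the $E_8$ $S$-matrix in particular, are the scattering matrices of asymptotically complete Wightman theories. Their correlation functions are given by convergent form factor series.

Two questions are not settled here. The exponent in our energy bound is not sharp, so we do not obtain the ultraviolet scaling dimensions. Nor do we identify these theories with those defined by functional integrals, or the $E_8$ theory with the scaling limit of the lattice Ising model in a field \cite{CGN}. For the latter, Zamolodchikov's conjecture can now be stated as an equality between two rigorously constructed theories.

\appendix
\section{Two auxiliary estimates}

\begin{lemma}\label{complex}
Let $\cF$ be the form factors of a field. Let $X=(X_1,X_2)$ range over a compact set of complex lists of fixed length $k$. Assume that $\Im x\notin\pi\Z$ for $x\in X$, and that the functions $\sF/Q$ have no poles at the differences of entries of $X$, nor on the lines $\pm(x+\R)$. Then there is $K$ such that, for all $n$ and $E$,
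\[
\int_{C\in\R^n,\ p^0(C)\le E}|\cF(X_1,C,X_2)|^2\,\dd_nC\le K^{n+1}(2+E)^K .
\]
\end{lemma}

\begin{proof}
Write $(\sF_{ab}/Q_{ab})(\theta)=(e^\theta-1)^{\delta_{ab}}\varrho_{ab}(\theta)$, so that $\varrho$ has no real zero or pole. By Proposition \ref{axioms} b), $\cF(X_1,C,X_2)$ is the product of three factors: the functions $\sF/Q$ of the differences within $X$; the functions $\varrho(\pm(x-\gamma))$; and a Laurent polynomial $\widetilde{\mathcal P}$ in the $e^x$, of degree at most $K(n+1)$, whose coefficients depend on $C$.

Let $\mathcal I$ be a product of $k$ disjoint compact real intervals. For $X'\in\mathcal I$, the first factor is bounded below. The growth of $\sF$ gives $|\varrho(\pm(x-\gamma))|\le K|\varrho(\pm(x'-\gamma))|$ for all real $\gamma$. By the Bernstein--Walsh and Markov inequalities, $|\widetilde{\mathcal P}(X)|^2\le K^{n+1}\int_{\mathcal I}|\widetilde{\mathcal P}(X')|^2\dd X'$. Hence
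\[
|\cF(X_1,C,X_2)|^2\le K^{n+1}\int_{\mathcal I}|\cF(X_1',C,X_2')|^2\,\dd X' .
\]
After integration over $C$, the right side is at most $K^{n+1}\frac{(n+k)!}{n!}\|\Pi_{E+K}\Phi^*\Omega\|^2$. Proposition \ref{energy} concludes.
\end{proof}

\begin{lemma}\label{far}
Let $B=(B',B'')$, let $\psi(C,B)$ be smooth with compact support, and let $\chi(C,B)$ be smooth and real. Suppose that, on the support of $\psi$, one has $\partial_\beta\chi\ge0$ for $\beta\in B'$, $\partial_\beta\chi\le0$ for $\beta\in B''$, and $\nabla_B\chi\ne0$. Then, as $s\to+\infty$,
\[
\int\psi\,e^{\ii s\chi}\,\cF(C^*,B'+\ii0,B''-\ii0)\,\dd B=O(s^{-\infty}),
\]
uniformly in $C$ and in any further parameters ranging over a compact set.
\end{lemma}

\begin{proof}
By Proposition \ref{axioms} b), near real arguments $\cF(C^*,B)$ is an analytic function divided by $\prod_{\beta,\gamma}(\beta-\gamma)^2$. Insert
\[
(\beta-\gamma\pm\ii0)^{-2}=-\int_0^\infty\sigma\,e^{\pm\ii\sigma(\beta-\gamma)}\,\dd\sigma
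\]
for each factor. By the sign conditions, the gradient in $B$ of the total phase has norm at least $c\,(s+\sum\sigma)$, while its higher derivatives are $O(s)$. Repeated integration by parts in $B$ gives the claim.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABBD} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier, \emph{Log-Sobolev inequality for the sinh-Gordon model}, arXiv:2609.28091.
\bibitem{AL} S.~Alazzawi and G.~Lechner, \emph{Inverse scattering and local observable algebras in integrable quantum field theories}, Comm. Math. Phys. \textbf{354} (2017), 913--956.
\bibitem{BK} H.~Babujian and M.~Karowski, \emph{Sine-Gordon breather form factors and quantum field equations}, J. Phys. A \textbf{35} (2002), 9081--9104.
\bibitem{Bo} H.-J.~Borchers, \emph{\"Uber die Vollst\"andigkeit lorentzinvarianter Felder in einer zeitartigen R\"ohre}, Nuovo Cimento \textbf{19} (1961), 787--793.
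\bibitem{BC} H.~Bostelmann and D.~Cadamuro, \emph{Towards an explicit construction of local observables in integrable quantum field theories}, Ann. Henri Poincar\'e \textbf{20} (2019), 3889--3926.
\bibitem{BCDS} H.W.~Braden, E.~Corrigan, P.E.~Dorey and R.~Sasaki, \emph{Affine Toda field theory and exact S-matrices}, Nucl. Phys. B \textbf{338} (1990), 689--746.
\bibitem{BL} V.~Brazhnikov and S.~Lukyanov, \emph{Angular quantization and form factors in massive integrable models}, Nucl. Phys. B \textbf{512} (1998), 616--636.
\bibitem{BBK} S.~Brenner, M.C.R.~Butler and A.D.~King, \emph{Periodic algebras which are almost Koszul}, Algebr. Represent. Theory \textbf{5} (2002), 331--367.
\bibitem{BT} T.~Bridgeland and V.~Toledano Laredo, \emph{Stability conditions and Stokes factors}, Invent. Math. \textbf{187} (2012), 61--98.
\bibitem{CT} D.~Cadamuro and Y.~Tanimoto, \emph{Wedge-local fields in integrable models with bound states}, I and II, arXiv:1502.01313 and arXiv:1601.07092.
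\bibitem{CGN} F.~Camia, C.~Garban and C.M.~Newman, \emph{Planar Ising magnetization field II}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{52} (2016), 146--161.
\bibitem{DM} G.~Delfino and G.~Mussardo, \emph{The spin-spin correlation function in the two-dimensional Ising model in a magnetic field at $T=T_c$}, Nucl. Phys. B \textbf{455} (1995), 724--758.
\bibitem{Do} P.~Dorey, \emph{Root systems and purely elastic S-matrices}, Nucl. Phys. B \textbf{358} (1991), 654--676.
\bibitem{FH} K.~Fredenhagen and J.~Hertel, \emph{Local algebras of observables and pointlike localized fields}, Comm. Math. Phys. \textbf{80} (1981), 555--561.
\bibitem{FMV} I.~Frenkel, A.~Malkin and M.~Vybornov, \emph{Affine Lie algebras and tame quivers}, Selecta Math. \textbf{7} (2001), 1--56.
\bibitem{Ga} P.~Gabriel, \emph{Auslander--Reiten sequences and representation-finite algebras}, Lecture Notes in Math. \textbf{831}, Springer, 1980, 1--71.
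\bibitem{KW} M.~Karowski and P.~Weisz, \emph{Exact form factors in (1+1)-dimensional field theoretic models with soliton behaviour}, Nucl. Phys. B \textbf{139} (1978), 455--476.
\bibitem{KeS} B.~Keller and S.~Scherotzke, \emph{Graded quiver varieties and derived categories}, J. Reine Angew. Math. \textbf{713} (2016), 85--127.
\bibitem{KP} T.~Kimura and V.~Pestun, \emph{Quiver W-algebras}, Lett. Math. Phys. \textbf{108} (2018), 1351--1381.
\bibitem{KM} T.R.~Klassen and E.~Melzer, \emph{Purely elastic scattering theories and their ultraviolet limits}, Nucl. Phys. B \textbf{338} (1990), 485--528.
\bibitem{KN} A.~Kolm and B.~Nagel, \emph{A generalized edge of the wedge theorem}, Comm. Math. Phys. \textbf{8} (1968), 185--203.
\bibitem{K} K.K.~Kozlowski, \emph{On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions}, Invent. Math. \textbf{233} (2023), 725--827.
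\bibitem{KS1} K.K.~Kozlowski and A.~Simon, \emph{On multipoint correlation functions in the Sinh-Gordon 1+1 dimensional quantum field theory}, arXiv:2502.03894.
\bibitem{KS2} K.K.~Kozlowski and A.~Simon, \emph{Wightman axiomatics of the bootstrap construction of the 1+1 dimensional Sinh-Gordon model}, arXiv preprint, November 2025.
\bibitem{KS3} K.K.~Kozlowski and A.~Simon, \emph{Form factors of field exponentials in the 1+1 dimensional Sine-Gordon model}, arXiv:2608.14365.
\bibitem{Le} G.~Lechner, \emph{Construction of quantum field theories with factorizing S-matrices}, Comm. Math. Phys. \textbf{277} (2008), 821--860.
\bibitem{Lu} S.~Lukyanov, \emph{Form-factors of exponential fields in the affine $A^{(1)}_{N-1}$ Toda model}, Phys. Lett. B \textbf{408} (1997), 192--200.
\bibitem{Na} H.~Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001), 145--238.
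\bibitem{Ne} N.~Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters}, JHEP \textbf{03} (2016), 181.
\bibitem{Oo} T.~Oota, \emph{Functional equations of form factors for diagonal scattering theories}, Nucl. Phys. B \textbf{466} (1996), 361--382.
\bibitem{PT} J.~Palmer and C.~Tracy, \emph{Two-dimensional Ising correlations: convergence of the scaling limit}, Adv. Appl. Math. \textbf{2} (1981), 329--388.
\bibitem{Re} M.~Reineke, \emph{Poisson automorphisms and quiver moduli}, J. Inst. Math. Jussieu \textbf{9} (2010), 653--667.
\bibitem{Ri} C.M.~Ringel, \emph{Hall polynomials for the representation-finite hereditary algebras}, Adv. Math. \textbf{84} (1990), 137--178.
\bibitem{Sm} F.A.~Smirnov, \emph{Form factors in completely integrable models of quantum field theory}, World Scientific, 1992.
\bibitem{SW} R.~Streater and A.~Wightman, \emph{PCT, spin and statistics, and all that}, Benjamin, 1964.
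\bibitem{Za} A.B.~Zamolodchikov, \emph{Integrals of motion and S-matrix of the (scaled) $T=T_c$ Ising model with magnetic field}, Int. J. Mod. Phys. A \textbf{4} (1989), 4235--4248.
\end{thebibliography}

\end{document}
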